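\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\scZ}{\mathcal Z}
\newcommand{\scL}{\mathcal L}
\newcommand{\scA}{\mathcal A}
\newcommand{\scC}{\mathcal C}
\newcommand{\scD}{\mathcal D}
\newcommand{\scN}{\mathcal N}
\newcommand{\scT}{\mathcal T}
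\newcommand{\red}{\mathrm{red}}
\newcommand{\rf}{\mathrm{ref}}
\renewcommand{\epsilon}{\varepsilon}

\title{Degenerations of cscK manifolds without K-semistable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of constant scalar curvature K\"ahler manifolds cannot in general be compactified by K-semistable varieties. In every dimension at least two we construct a one-parameter family of such manifolds, with finite automorphism groups, which has no K-semistable limit after any base change. For a family of fibred fourfolds we show that the infimum of the CM degrees of its models is $r+r'\pi$, with $r,r'$ rational and $r'\neq0$. It follows that there is no limit even if real polarisations are allowed.

The main general ingredient is that a K-semistable limit, with arbitrary polarisation and semi-log canonical singularities, minimises the CM degree.
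\end{abstract}

\maketitle

\section{Introduction}

A central motivation for studying constant scalar curvature K\"ahler (cscK) metrics is that the manifolds admitting them should have good moduli spaces. Fujiki-Schumacher constructed a separated moduli space of polarised cscK manifolds with discrete automorphism group, and showed that its compact subspaces are projective \cite{FS}. Dervan-Sektnan reproved these properties using quotients of Chow varieties, and used the moduli space to construct extremal metrics on fibrations \cite{DS}. Such a moduli space is rarely compact, and the natural hope is to compactify it by adding singular K-semistable varieties. The purpose of this paper is to prove that this cannot be done in general.

We first recall where the hope comes from. A family of canonically polarised manifolds over a punctured curve has, after base change, a stable limit \cite{Kol}, and by work of Odaka stability here is equivalent to K-stability \cite{Od1}. A family of K\"ahler-Einstein Fano manifolds has a K-polystable limit, and the moduli space of K-polystable Fano varieties is projective \cite{LXZ}. Chow stability cannot play the same role: Wang-Xu showed that asymptotically Chow semistable limits need not exist \cite{WX}. This leaves K-stability as the candidate for arbitrary polarisations, as in the K-moduli programme of \cite{Od3}. Dervan-Ross single out properness as the subtle point \cite{DR}, and to our knowledge it has remained undecided.

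Consider a smooth family of polarised manifolds over a punctured curve. By a \emph{limit} we mean the central fibre of a flat projective extension of the family, after any finite base change, to which the polarisation extends as a relatively ample $\Q$-line bundle. As usual in moduli theory, we require the extension to be $\Q$-Gorenstein with semi-log canonical (slc) central fibre. The slc condition is no restriction for us, since a demi-normal $\Q$-Gorenstein variety which is K-semistable is slc \cite{Od1}. Limits may be reducible, and no bound is placed on any index.

Our first result is the following:

\begin{theorem}\label{thm:one}
For every $n\geq2$ there is a smooth family of $n$-dimensional polarised manifolds over a punctured curve, such that every fibre has finite automorphism group and admits a cscK metric, and such that no limit is K-semistable. The fibres have ample canonical bundle, and the ray spanned by the polarisation can be taken arbitrarily close to the canonical ray.
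\end{theorem}

Thus the valuative criterion for properness fails for K-semistable varieties, and it fails arbitrarily near a polarisation for which it holds. The dimension is optimal, by stable reduction for curves.

In these examples the polarisation of the limit is forced to have an irrational coefficient. One might therefore try to rescue the theory by allowing the polarisation to extend only as an $\R$-line bundle. Our main result is that this does not help. It is stated in terms of the CM degree of an extension of the family, or \emph{model}, which we recall in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:two}
There is a smooth family of polarised fourfolds over a punctured curve, such that every fibre has finite automorphism group and admits a cscK metric, and such that the infimum of the CM degrees of all models is
$$r+r'\pi,\qquad r,r'\in\Q,\quad r'\neq0.$$
No model attains this infimum, and no limit is K-semistable, even if real polarisations are allowed.
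\end{theorem}

The fourfolds are fibred over curves, with general fibre the blow-up of $\pr^3$ along two skew lines, and the degeneration comes from pinching the base. Models correspond roughly to piecewise affine convex functions on an interval, whose affine pieces give components of the central fibre. The optimal function turns out to be strictly convex on a subinterval. Informally, the limit would need a continuum of components.

\subsection{The CM degree}
To prove such results one must control all limits at once. We do this through the following statement, conjectured by Odaka (see \cite{Hat}).

\begin{theorem}\label{thm:min}
If a limit is K-semistable, then the corresponding model minimises the CM degree among all models.
\end{theorem}

This was proved by Wang-Xu for canonically polarised limits \cite{WX}, and by Hattori for cscK manifolds and for specially K-stable varieties \cite{Hat}; the latter paper also surveys the Fano and Calabi-Yau cases. For us it is essential to allow reducible limits with arbitrary polarisation.

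Our proof compares two models over a surface, as in the approach to separatedness of \cite{BX,AHLH}. The family does not extend over one point of this surface, and has to be approximated there without increasing the CM degree by much. We subtract a small multiple of the canonical class from the polarisation, take a Fujita approximation, and add the canonical class back by passing to a canonical model. Perturbing in the canonical direction goes back to Li-Xu \cite{LX}, and the approximation problem is close to the one solved for smooth varieties by Trusiani \cite{Tru}. The same argument reduces the computation of the infimum to torus equivariant models.

\subsection{The examples}
The mechanism behind Theorem \ref{thm:one} is that all components of a K-semistable limit must have the same average scalar curvature, as is known for nodal curves \cite{LW}. For curves this is a linear condition on the polarisation, but for surfaces it is quadratic. Theorem \ref{thm:two} reduces to a one-dimensional variational problem, similar to the one Sz\'ekelyhidi used to minimise the Calabi functional on a ruled surface \cite{Sz}. Theorem \ref{thm:one} uses only published existence results for cscK metrics. The metrics in Theorem \ref{thm:two} come from the uniform Yau-Tian-Donaldson theorem of the preprint \cite{Tru}, which is used nowhere else.

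\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelim} collects definitions and the existence results we use. Theorem \ref{thm:min} is proved in Section \ref{sec:min}, Theorem \ref{thm:one} in Section \ref{sec:canonical}, and Theorem \ref{thm:two} in Section \ref{sec:four}.

\vspace{4mm}\noindent{\bf Notation:} We work over $\C$. Line bundles are written additively, and pullbacks are usually omitted. A polarisation is a relatively ample $\Q$-line bundle, unless it is called real. The fibres $(X,L)$ of a family have dimension $n$, and $\bar S=-nK_X.L^{n-1}/L^n$ is their average scalar curvature.

\section{Preliminaries}\label{sec:prelim}

\subsection{Models}
A flat projective morphism $f:\X\to S$ to a smooth variety is \emph{locally stable} if $K_{\X/S}$ is $\Q$-Cartier and all fibres are slc. This property is preserved by base change. If the general fibre is smooth, then $\X$ has canonical singularities, and $(\X,f^*D)$ is log canonical for every simple normal crossing (snc) divisor $D\subset S$ \cite[Chapters 2 and 4]{Kol}.

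Let $B$ be a smooth projective curve and let $o\in B$. Let $(\X^*,\scL^*)$ be a locally stable polarised family over $B\setminus\{o\}$ which is smooth near $o$. The families we construct near $o$ are brought to this form by passing to a cover of $B$ which is \'etale over $o$, and applying the proof of Lemma \ref{lem:approx} at the other singular fibres. This can be done equivariantly for a torus action.

Fix a rational function $t$ with a simple zero at $o$, and let $B_e\to B$ be the cover obtained by extracting $t^{1/e}$. We write $o$ also for the unique point over $o$. These are the only base changes we need. Indeed, any pointed curve finite over $(B,o)$ has the same completed local ring as some $B_e$, and an extension of the family is determined by the lattices it defines in the spaces of sections over the generic point, which are insensitive to completion.

\begin{definition}
A \emph{model} is a normal flat projective polarised family $(\X,\scL)\to B_e$, for some $e$, which extends the pullback of $(\X^*,\scL^*)$. In a \emph{real model} we allow $\scL$ to be a relatively ample sum of a $\Q$-line bundle extending $\scL^*$ and a real combination of Cartier divisors supported over $o$. The \emph{CM degree} is
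\begin{equation}\label{eq:CM}
\CM(\X,\scL)=\frac1e\left(K^{\log}_{\X}.\scL^n+\frac{\bar S}{n+1}\scL^{n+1}\right),\qquad K^{\log}_\X=K_{\X/B_e}+\X_{o,\red}-\X_o.
\end{equation}
We write $\CM_{\inf}$ for its infimum over all models. A \emph{limit} is the central fibre of a locally stable model.
\end{definition}

When $\X_o$ is reduced, $e\CM$ is the degree of the CM line bundle, up to a fixed positive factor. The number \eqref{eq:CM} is unchanged by normalised base change, by pulling $\scL$ back to a higher birational model, and by twisting $\scL$ by a line bundle from the base. The difference of the CM degrees of two models depends only on their germs over $o$. The CM degree of a model is rational, and by continuity that of a real model is at least $\CM_{\inf}$.

\begin{lemma}\label{lem:approx}
The CM degree of any model is a limit of CM degrees of locally stable models. These can be chosen equivariant if the given model is equivariant for a torus acting on the fibres.
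\end{lemma}

\begin{proof}
Take an equivariant log resolution over a neighbourhood of $o$ which only changes the central fibre. Make the pullback of $\scL$ relatively ample by subtracting a small exceptional divisor. Then make a base change of degree divisible by the multiplicities of the central fibre, and normalise. The result is toroidal near $o$ with reduced central fibre, and is locally stable \cite[Section 7.2]{KM}.
\end{proof}

\subsection{K-semistability}
We need \eqref{eq:CM} also when the general fibre is slc. Let $(\scT,\scN)\to\Gamma$ be a flat polarised family over a smooth projective curve, locally stable away from a point $s$. Let $\scT^\nu$ be its normalisation, and let $\mathcal E\subset\scT^\nu$ be the closure of the conductor over $\Gamma\setminus\{s\}$. We define $\CM(\scT,\scN)$ by \eqref{eq:CM} on $\scT^\nu$, with $e=1$ and
$$K^{\log}_\scT=K_{\scT^\nu/\Gamma}+\mathcal E+\scT^\nu_{s,\red}-\scT^\nu_s.$$

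Suppose that $(\scT,\scN)\to\pr^1$ is a compactified test configuration for an slc variety. After a sufficiently divisible base change, and normalisation along the central fibre only, its Donaldson-Futaki invariant is a positive multiple of $\CM(\scT,\scN)$ \cite{Od2,BHJ}. Thus \emph{K-semistability implies that $\CM(\scT,\scN)\geq0$ for every test configuration}. For real polarisations we take this inequality, for all test configurations with real polarisation, as the definition.

\subsection{Existence of cscK metrics}
We use two sufficient conditions. The first combines the work of Song-Weinkove on the Mabuchi functional with that of Chen-Cheng.

\begin{theorem}\cite{SW,CC}\label{thm:SW}
Let $(X,L)$ be a polarised manifold and put $\mu=K_X.L^{n-1}/L^n$. If $K_X$ and $n\mu L-(n-1)K_X$ are ample, then $c_1(L)$ contains a cscK metric.
\end{theorem}

For the second, let $J(\scT,\scN)$ be the non-Archimedean $J$-functional of a test configuration. It is the difference between the largest and the mean normalised weight of the associated filtration \cite{BHJ}. The result is due to Trusiani, and builds on \cite{Li,BJ}.

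\begin{theorem}\cite{Tru}\label{thm:Tru}
Let $(X,L)$ be a polarised manifold such that $G=\Aut_0(X,L)$ is reductive and the Futaki invariant vanishes. Suppose there is $\delta>0$ such that every normal $G$-equivariant test configuration satisfies
$$\CM(\scT,\scN)\geq\delta\inf_\xi J(\scT_\xi,\scN_\xi),$$
the infimum being over all twists by real one-parameter subgroups $\xi$ of the centre of $G$. Then $c_1(L)$ contains a cscK metric.
\end{theorem}

\section{Minimising the CM degree}\label{sec:min}

\subsection{Families over a punctured surface}
Let $S$ be a smooth quasi-projective surface. Let $\Gamma,\Gamma'\subset S$ be smooth curves meeting transversally in a single point $s$, with $\Gamma$ projective. Suppose we are given locally stable polarised families
$$(\X^\circ,\scL)\to S\setminus\{s\},\qquad(\X^\flat,\scL^\flat)\to S$$
with smooth general fibre, and an isomorphism between them over $S\setminus\Gamma'$. The second family serves only as a reference. Write $K$ and $K^\flat$ for the relative canonical classes, and $f$ for any of the maps to $S$.

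The Deligne pairings $\langle\scL^{n+1}\rangle$ and $\langle K.\scL^n\rangle$ extend uniquely to $\Q$-line bundles on $S$. We use the same symbols for their degrees on $\Gamma$, and set
$$\CM_\Gamma=\langle K.\scL^n\rangle+\frac{\bar S}{n+1}\langle\scL^{n+1}\rangle.$$

\begin{proposition}\label{prop:key}
For every $\eta>0$, the restriction of $(\X^\circ,\scL)$ to $\Gamma\setminus\{s\}$ extends to a flat polarised family $(\scT,\scN)\to\Gamma$ with
$$\CM(\scT,\scN)\leq\CM_\Gamma+\eta.$$
If a torus acts on $(\X^\circ,\scL)$, covering an action on $S$ which preserves $\Gamma$ and $\Gamma'$, then the extension can be chosen equivariant.
\end{proposition}

\begin{proof}
We compare line bundles which are identified over the generic point of $S$. An inequality between two of them means that their difference is effective on a common birational model.

Twisting by a line bundle from $S$ does not affect the statement. We subtract a multiple of $f^*\Gamma'$ from $\scL^\flat$, and then twist $\scL$ and $\scL^\flat$ by a sufficiently ample line bundle. In this way we may assume that $\scL^\flat$ is ample, and that there is a constant $C$ such that for all small $\epsilon\geq0$
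\begin{equation}\label{eq:sandwich}
\scL^\flat-\epsilon K^\flat\leq\scL-\epsilon K\leq\scL^\flat-\epsilon K^\flat+Cf^*\Gamma'\quad\text{over }S\setminus\{s\}.
\end{equation}
Enlarging $C$, we may also assume that $\scL^\flat+uK^\flat$ is ample for $|u|\leq1/C$.

Let $\epsilon$ be small and rational, and put $v(\epsilon)=\langle(\scL-\epsilon K)^{n+1}\rangle$. For $m$ sufficiently divisible, the direct image of $m(\scL-\epsilon K)$ extends uniquely to a vector bundle $E_m^\epsilon$ on $S$. These bundles form a graded algebra. By the Knudsen-Mumford expansion,
\begin{equation}\label{eq:KM}
\deg E^\epsilon_m|_\Gamma=v(\epsilon)\frac{m^{n+1}}{(n+1)!}+O(m^n).
\end{equation}
From now on $\epsilon>0$.

\emph{Step 1: a Fujita approximation.}
Let $\scT^\flat_i$ be the irreducible components of $\X^\flat|_\Gamma$, and let $W_{m,i}$ be the restriction of $H^0(\Gamma,E_m^\epsilon|_\Gamma)$ to $\scT_i^\flat$. By \eqref{eq:sandwich}, $W_{\bullet,i}$ is a graded linear series which contains an ample series. Since $\X^\flat|_\Gamma$ is reduced, $\sum_i\dim W_{m,i}\geq h^0(\Gamma,E_m^\epsilon|_\Gamma)$. So by \eqref{eq:KM} and Riemann-Roch on $\Gamma$, the volumes of these series add up to at least $v(\epsilon)$.

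Let $kA_i$ be the moving part of $W_{k,i}$ on a resolution of $\scT^\flat_i$. Then $A_i$ is nef. By Fujita approximation for graded linear series \cite[Theorem 3.5]{LM}, we can fix a sufficiently divisible $k$ such that the numbers $a_i=A_i^{n+1}$ satisfy
\begin{equation}\label{eq:a}
\sum_ia_i\geq v(\epsilon)-\epsilon^2.
\end{equation}

Let $\Y$ be an equivariant resolution of the closure of $\X^\circ$ in $\pr(E_k^\epsilon)$, such that $\Theta=f^{-1}(\Gamma\cup\Gamma')_\red$ is snc. Let $k\scA$ be the tautological line bundle. Then $\scA$ is semiample over $S$, agrees with $\scL-\epsilon K$ over $S\setminus\{s\}$, and satisfies $\scA\geq\scL^\flat-\epsilon K^\flat$. Its restriction to the strict transform of $\scT_i^\flat$ is at least $A_i$.

\emph{Step 2: the canonical model.}
Put $K^{\log}_\Y=K_\Y+\Theta-f^*(K_S+\Gamma+\Gamma')$. Local stability of the two families gives $K^{\log}_\Y\geq K^\flat$, and shows that $K^{\log}_\Y-K$ is effective and exceptional over $\X^\circ$.

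Let $\Delta$ be a general effective divisor with small coefficients, $\Q$-linearly equivalent over $S$ to $\epsilon^{-1}\scA$. The pair $(\Y,\Theta+\Delta)$ is log canonical. It becomes klt after subtracting a small multiple of $f^*(\Gamma+\Gamma')$, which is trivial over $S$. Hence by \cite[Theorem 1.2]{BCHM} the relatively big divisor $\scA+\epsilon K^{\log}_\Y$ has a canonical model $(\scZ,\scN)\to S$, and $(\scZ,\Theta_\scZ+\Delta_\scZ)$ is log canonical. The model is independent of $\Delta$, is equivariant, and equals $(\X^\circ,\scL)$ over $S\setminus\{s\}$.

Let $\scT\subset\scZ$ be the closure of the family over $\Gamma\setminus\{s\}$. It is flat over $\Gamma$. Denote its components by $\scT_i$, and put $b_i=\scN^{n+1}.\scT_i$.

\emph{Step 3: comparing volumes.}
We have $f_*(m\scN)\subset E^0_m$, since the two sheaves agree away from $s$. For large divisible $m$, the sheaf $f_*(m\scN)$ surjects onto the direct image of $m\scN|_\scT$. The latter therefore embeds in $E_m^0|_\Gamma$, with the same rank. Comparing degrees gives
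\begin{equation}\label{eq:b}
\sum_ib_i\leq v(0).
\end{equation}

Every relatively semiample divisor below $\scA+\epsilon K^{\log}_\Y$ is also below $\scN$. Applying this twice, with $\theta=C\epsilon$, we obtain
$$\scN\geq\scL^\flat,\qquad\scN\geq(1-\theta)\scA+\theta\big(\scL^\flat+(C^{-1}-\epsilon)K^\flat\big).$$
In both cases the difference is supported over $\Gamma'$, so the inequality restricts to each $\scT_i$. The first inequality shows that $\scN$ is non-negative on horizontal curves in $\scT$. As $\scN$ is relatively ample, it is nef on $\scT$, and $b_i\geq(\scL^\flat)^{n+1}.\scT^\flat_i>0$. The second inequality then gives $b_i\geq(1-\theta)^{n+1}a_i$. Together with \eqref{eq:a} and \eqref{eq:b}, this yields
\begin{equation}\label{eq:close}
b_i-a_i=O(\epsilon),\qquad b_i^{-1}=O(1),\qquad\sum_ib_i=v(0)+O(\epsilon),
\end{equation}
with constants independent of $\epsilon$ and $k$.

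\emph{Step 4: adjunction.}
Adjunction for $(\scZ,\Theta_\scZ+\Delta_\scZ)$ gives an effective different $\Diff$ on $\scT^\nu$. It contains the conductor $\mathcal E$. It also contains $\scT^\nu_{s,\red}$. Indeed, a vertical prime divisor over $s$ lies both on a component of $\scT$ and on a component of $f^*\Gamma'$. These both have coefficient one in $\Theta_\scZ$, so the coefficient of the different is one, by the classification of log canonical surface pairs \cite[Theorem 4.15]{KM}.

Now compute $\Diff$ on a common log resolution of $\Y$ and $\scZ$. It contains in addition the pushforward of the restriction of $\Delta$ to the strict transform of $\scT$. Since $\Delta$ is general, this has no component in common with $\mathcal E+\scT^\nu_{s,\red}$. Intersecting with the nef class $\scN^n$, we obtain on $\scT$
$$\scN^{n+1}\geq\epsilon K^{\log}_\scT.\scN^n+\scA.\scN^n.$$
By the Khovanskii-Teissier inequality, $\scA.\scN^n.\scT_i\geq A_i.\scN^n\geq a_i^{1/(n+1)}b_i^{n/(n+1)}$. Using \eqref{eq:close}, and then \eqref{eq:a} and \eqref{eq:b}, we find
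\begin{align*}
\epsilon K^{\log}_\scT.\scN^n&\leq\sum_ib_i\Big(1-(a_i/b_i)^{1/(n+1)}\Big)=\frac{\sum_i(b_i-a_i)}{n+1}+O(\epsilon^2)\\
&\leq\frac{v(0)-v(\epsilon)}{n+1}+O(\epsilon^2)=\epsilon\langle K.\scL^n\rangle+O(\epsilon^2).
\end{align*}
As $\scN^{n+1}=\langle\scL^{n+1}\rangle+O(\epsilon)$ on $\scT$, it follows that $\CM(\scT,\scN)\leq\CM_\Gamma+O(\epsilon)$.
\end{proof}

\begin{remark}\label{rmk:real}
The proposition holds also when $(\scL,\scL^\flat)$ is a convex combination of pairs of polarisations with real coefficients, with $\scN$ then a real polarisation. Two changes are needed.

In Step 1, write the pair as a convex combination, with weights $t_j$, of rational pairs in a fixed small neighbourhood. Arrange that $t_1=1-\epsilon^2$ and that the first pair is within $O(\epsilon^2)$ of the given one. Perform Step 1 for each rational pair, on a common $\Y$, and set $\scA=\sum t_j\scA^{(j)}$ and $A_i=t_1A_i^{(1)}$. Then \eqref{eq:a} holds with error $O(\epsilon^2)$. The restriction of $\scA$ still exceeds $A_i$ by a pseudoeffective class, which is all that Steps 3 and 4 use.

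In Step 3, prove \eqref{eq:b} for rational polarisations on $\scZ$ converging to $\scN$, and pass to the limit. The rest is unchanged, as \cite{BCHM} applies to real boundaries.
\end{remark}

\subsection{Two consequences}
The first consequence is Theorem \ref{thm:min}, in the following form.

\begin{corollary}\label{cor:min}
Let $(\X,\scL)$ be a locally stable model, possibly real, with K-semistable central fibre. Then $\CM(\X,\scL)=\CM_{\inf}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:approx} it suffices to compare with a locally stable model $(\X',\scL')$. After base change we may assume that both models live over $B$. Let $S$ be the blow-up of $B\times\pr^1$ at $(o,0)$, with $\C^*$ acting on the second factor. Let $\Gamma$ be the strict transform of $\{o\}\times\pr^1$, and let $\Gamma'$ be the exceptional curve.

Define $\X^\circ$ to be the pullback of $\X$ over $S\setminus\Gamma'$ and the pullback of $\X'$ over $S\setminus\Gamma$, glued along $\X^*$. Take $\X^\flat=\X\times_BS$. Each Deligne pairing of $\X^\circ$ is the pullback of that of $\X$, twisted by $d\,\Gamma'$, where $d$ is the difference of the corresponding intersection numbers on $\X'$ and $\X$. Since $\Gamma.\Gamma'=1$,
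$$\CM_\Gamma=\CM(\X',\scL')-\CM(\X,\scL).$$
Over $\Gamma\setminus\{s\}$ the family is the trivial one with fibre $\X_o$. So the equivariant extensions given by Proposition \ref{prop:key} are test configurations for $(\X_o,\scL_o)$. K-semistability now implies $\CM_\Gamma\geq0$.
\end{proof}

\begin{corollary}\label{cor:equiv}
If a torus $T$ acts on the fibres of $(\X^*,\scL^*)$, then $\CM_{\inf}$ is the infimum of the CM degrees of the $T$-equivariant models.
\end{corollary}

\begin{proof}
Let $(\X,\scL)$ be a locally stable model, say over $B$, which is equivariant for a subtorus $T'$. Let $\lambda:\C^*\to T$ be a one-parameter subgroup. Take $S=B\times\C$, $\Gamma=B\times\{0\}$ and $\Gamma'=\{o\}\times\C$. Form $\X^\circ$ by gluing $\X\times\C^*$ to $\X^*\times\C$ through $(x,u)\mapsto(\lambda(u)x,u)$, and take $\X^\flat=\X\times\C$.

Scaling $u$ on $\X\times\C^*$ extends to an action on $\X^\circ$, which commutes with $T'$ and restricts to $\lambda$ over $\Gamma$. A line bundle on $S$ has the same degree on $B\times\{0\}$ as on $B\times\{1\}$, so $\CM_\Gamma=\CM(\X,\scL)$. Proposition \ref{prop:key} and normalisation therefore give a model which is equivariant for $T'$ and $\lambda$, with CM degree at most $\CM(\X,\scL)+\eta$. The result follows by Lemma \ref{lem:approx} and induction on the rank of $T'$.
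\end{proof}

\section{Degenerations near the canonical class}\label{sec:canonical}

\subsection{Balanced models}
We begin with a criterion which computes $\CM_{\inf}$. It is an algebraic counterpart of the bounds on the Mabuchi functional in \cite{SW}. Put $\mu=-\bar S/n$.

\begin{lemma}\label{lem:balanced}
Let $(\X,\scL)$ be a locally stable real model over $B$, and put $K=K_{\X/B}$. Suppose that $\mu>0$, that $K$ and $n^2\mu\scL-(n^2-1)K$ are nef on $\X_o$, and that
$$(K.\scL^{n-1}-\mu\scL^n).X_i=0$$
for each component $X_i$ of $\X_o$. Then $\CM(\X,\scL)=\CM_{\inf}$.
\end{lemma}

\begin{proof}
Let $(\X',\scL')$ be any model. After base change we may pull $\scL'$ back to a model dominating $\X$, where $\scL'=\scL+V$ with $V$ supported over $o$. By local stability $K^{\log}\geq K$ on that model. Hence $e(\CM(\X',\scL')-\CM(\X,\scL))$ is at least
$$K.(\scL'^n-\scL^n)-\frac{n\mu}{n+1}(\scL'^{n+1}-\scL^{n+1}).$$
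Expanding, this equals $nV.(K.\scL^{n-1}-\mu\scL^n)-V^2.P$, where
$$P=\frac{n\mu}{n+1}\scL'^{n-1}+\sum_{j=0}^{n-2}\scL'^j.\scL^{n-2-j}.\left(\frac{n(n-j)\mu}{n+1}\scL-(n-1-j)K\right).$$
The first term vanishes, because the pushforward of $V$ is a combination of the $X_i$. Since $(n-1-j)/(n-j)\leq(n-1)/n$, each bracket in $P$ is nef over $o$. Thus $V^2.P\leq0$ by the Hodge index theorem for fibres.
\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}
We first treat $n=2$. Let $h,l$ be the pullbacks of the hyperplane classes to $\pr^1\times\pr^2$. Let $f_1,f_2,g$ be general forms of bidegrees $(0,1)$, $(3,3)$ and $(3,4)$. For $t$ near $0$, the threefold $\{f_1f_2+tg=0\}$ has only ordinary double points, located at $f_1=f_2=g=t=0$.

Blowing up $\{f_2=t=0\}$ gives a small resolution $\X$ with snc central fibre $X_1\cup X_2$. Here $X_1\cong\pr^1\times\pr^1$ is unchanged, it has normal bundle $-3(h+l)$, and it is positive on the exceptional curves. The relative canonical class is $K=h+l$.

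Polarise the smooth fibres by $L=K+\theta h$, where $\theta=1/N$ and $N$ is a large integer. On a smooth fibre $h^2=0$, $h.l=4$ and $l^2=3$, so
$$\mu=\frac{11+4\theta}{11+8\theta}.$$
Consider the extensions $\scL_a=K+\theta h+aX_1$, which are ample over $o$ for small $a>0$. Put $x=1-3a$. Then $\scL_a|_{X_1}=(x+\theta)h+xl$, and so
$$\frac12\frac{d}{da}\CM(\X,\scL_a)=(K.\scL_a-\mu\scL_a^2).X_1=2x+\theta-2\mu x(x+\theta).$$
This vanishes at
$$x=\frac{1-\mu\theta+\sqrt{1+\mu^2\theta^2}}{2\mu},$$
which corresponds to $a_*=\theta/22+O(\theta^2)>0$. The analogous expression for $X_2$ then vanishes too, as the two add up to zero.

The class $4\mu\scL_{a_*}-3K$ is the sum of a class from $\pr^1\times\pr^2$ close to $h+l$ and a small positive multiple of $X_1$. It is therefore ample over $o$. By Lemma \ref{lem:balanced}, $\CM_{\inf}=\CM(\X,\scL_{a_*})$.

We claim that this number is irrational. With $P=N(11N+8)$ we have
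$$1+\mu^2\theta^2=\frac{P^2+11P+16}{P^2},\qquad(P+5)^2<P^2+11P+16<(P+6)^2.$$
So the rational cubic polynomial $a\mapsto\CM(\X,\scL_a)$ has two conjugate irrational critical points. Its two critical values are distinct and conjugate, hence irrational.

By Corollary \ref{cor:min}, a K-semistable limit would give a model of CM degree $\CM_{\inf}$. This is impossible, since the CM degree of a model is rational. The smooth fibres have ample canonical bundle, so their automorphism groups are finite. They admit cscK metrics by Theorem \ref{thm:SW}.

For $n>2$, take the product with a fixed manifold $Z$ of dimension $n-2$ with $K_Z$ ample, polarised by $K_Z$. The constant $\mu$ is replaced by $(2\mu+n-2)/n$, and the derivative of the CM degree in $a$ is multiplied by $\binom n2K_Z^{n-2}$. For $N$ large the hypotheses of Lemma \ref{lem:balanced} and Theorem \ref{thm:SW} still hold, and the same argument applies. \qed

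\section{A fibration with transcendental CM degree}\label{sec:four}

We now prove Theorem \ref{thm:two}. We first write down the solution of a one-dimensional problem, and then build a family whose CM degree is governed by that problem. The fibres of this family have continuous automorphisms, which we remove at the end by taking a free finite quotient.

\subsection{Profiles}
Define
$$p(\tau)=256-\tau^2,\qquad\bar S=\frac{64}{265},\qquad W=64-\bar Sp=\bar S(\tau^2+9).$$
The number $\bar S$ will be the average scalar curvature of our fourfolds. The function
$$\zeta=\frac pW=\frac1{\bar S}\left(\frac{265}{\tau^2+9}-1\right)$$
is strictly decreasing for $\tau>0$, and strictly convex for $\tau>\sqrt3$.

For $0<c<16$, let $\nu$ be the measure $W\,d\tau+p(c)(\delta_c+\delta_{-c})$ on $[-c,c]$. Suppose that $u$ is an even continuous function and that $\int u\,d\nu=\kappa\int p\,d\tau$. Then there is a unique even function $\Phi$ with
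$$\Phi''=Wu-\kappa p,\qquad\Phi(c)=0,\qquad\Phi'(c)=-p(c)u(c).$$
We call $\Phi$ the \emph{profile} of $(u,\kappa)$. For a Lipschitz convex function $h$, integration by parts gives
\begin{equation}\label{eq:parts}
\int hu\,d\nu-\kappa\int hp\,d\tau=\int\Phi\,h''.
\end{equation}
Let $I=\{2\leq|\tau|\leq15\}$.

\begin{lemma}\label{lem:z}
There are rational numbers $0<w_1<2$ and $15<w_2<c<16$, and an even continuous function $z_0>0$ on $[-c,c]$, with the following properties.
\begin{enumerate}[(i)]
\item On $I$ we have $z_0=\zeta$. Elsewhere $z_0$ is piecewise affine, with rational coefficients and break points.
\item There are rational $r_1,r_2>0$ such that $z_0''+\sum_ir_i(\delta_{w_i}+\delta_{-w_i})$ is a non-negative measure supported in $I$.
\item The profile $\Phi_0$ of $(z_0,1)$ exists, is non-negative, and vanishes on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We need $\Phi_0''=W(z_0-\zeta)$, with $\Phi_0=\Phi_0'=0$ at $2$ and at $15$.

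Let $z_0$ be a constant $\gamma$ on $[0,w_1]$, and affine on $[w_1,2]$ with $z_0(2)=\zeta(2)$. The linear equation $\int_0^2W(z_0-\zeta)\,d\tau=0$ determines a rational value of $\gamma$. As $w_1\to2$, this value tends to a weighted mean of $\zeta$ on $[0,2]$, which exceeds $\zeta(2)$. So the slope of $z_0$ on $[w_1,2]$ tends to $-\infty$. For $w_1$ close to $2$, the function $z_0$ therefore has a concave corner at $w_1$ and a convex corner at $2$. Moreover $z_0-\zeta$ is increasing on $[0,w_1]$ and positive on $[w_1,2)$, so it changes sign once, from negative to positive. Hence $\Phi_0'(0)=0$ and $\Phi_0'<0$ on $(0,2)$, and so $\Phi_0>0$ on $[0,2)$.

Next put $c=15+\eta$ and $w_2=15+\eta/2$, with $\eta>0$ small and rational. Let $z_0$ be affine on $[15,w_2]$ and on $[w_2,c]$, with values $\zeta(15)$, $(1+\alpha)\zeta(15)$ and $\beta\zeta(15)$ at the three points. The boundary conditions at $c$ are
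$$\int_{15}^c(c-\tau)W(z_0-\zeta)\,d\tau=0,\qquad\int_{15}^cW(z_0-\zeta)\,d\tau=-p(c)z_0(c).$$
This is a rational linear system for $(\alpha,\beta)$. After the first equation is divided by $\eta^2$, the system tends as $\eta\to0$ to
$$\frac\alpha4+\frac{\beta-1}{24}=0,\qquad\beta=0.$$
For small $\eta$ it thus has a rational solution close to $(1/6,0)$. The second equation then gives $p(c)z_0(c)=\eta W(15)\zeta(15)(1/6+o(1))>0$.

The two slopes of $z_0$ tend to $+\infty$ and $-\infty$ respectively. So $z_0$ has a convex corner at $15$ and a concave corner at $w_2$, and $z_0-\zeta$ changes sign once, from positive to negative. Thus $\Phi_0$ is first strictly convex and then strictly concave. As $\Phi_0(15)=\Phi_0'(15)=\Phi_0(c)=0$, it is positive on $(15,c)$. Finally $\zeta$ is convex on $[2,15]$, which completes the proof of (ii).
\end{proof}

Choose an integer $g_1\geq2$ such that, with $\kappa_1=16g_1$, the numbers $k_i=\kappa_1r_i$ are divisible by $4$. Put
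$$z=\kappa_1z_0,\qquad\Phi_1=\kappa_1\Phi_0,\qquad\psi=\sum_ik_i\max(|\tau|-w_i,0),\qquad y=y_0-\psi,$$
where $y_0>2c(k_1+k_2)$ is rational. By Lemma \ref{lem:z}, the function
$$h^*=\frac{z-y}{16}$$
is even and convex, and $(h^*)''$ is supported in $I$.

For an integer $g_2\geq2$, put $\kappa_2=16g_2$ and $\kappa=\kappa_1+\kappa_2$. Let $\ell=\ell_0-\psi$, where the rational number $\ell_0$ is determined by
\begin{equation}\label{eq:ell}
\int\ell\,d\nu=\kappa\int p\,d\tau.
\end{equation}
Let $\Phi$ be the profile of $(\ell,\kappa)$. Then $\Phi_2=\Phi-\Phi_1$ is the profile of $(\ell-z,\kappa_2)$.

\begin{lemma}\label{lem:g2}
For $g_2$ large we have $\ell>\max(y,z)$ and $\Phi\geq\Phi_2\geq c^2-\tau^2$.
\end{lemma}

\begin{proof}
Clearly $\ell_0\to\infty$ as $g_2\to\infty$. Let $\Psi$ be the profile of $(1,\kappa')$, where $\kappa'=\int d\nu/\int p\,d\tau$. By linearity, $\Phi_2-\ell_0\Psi$ is independent of $g_2$, and it is a $C^1$ function vanishing at $\pm c$. Now $\Psi''=W-\kappa'p$ is increasing on $[0,c]$, so $\Psi'$ is convex there. As $\Psi'(0)=0$ and $\Psi'(c)=-p(c)$, we get $\Psi\geq p(c)(c^2-\tau^2)/2c$.
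\end{proof}

We fix such a $g_2$ from now on.

\subsection{The family}
Let $F$ be the blow-up of $\pr^3=\pr(\C^2\oplus\C^2)$ along the two coordinate lines, with exceptional divisors $E_+$ and $E_-$. The group $G=\Aut_0(F)=(\mathrm{GL}_2\times\mathrm{GL}_2)/\C^*$ is reductive with one-dimensional centre. Let $T\subset G$ be the diagonal torus. The polarisation $L_F=\mathcal O(32)-(16-c)(E_++E_-)$ has moment polytope
$$\Pi=\{w=(\tau,\sigma_1,\sigma_2):|\tau|\leq c,\quad0\leq\sigma_1\leq16+\tau,\quad0\leq\sigma_2\leq16-\tau\},$$
where $E_\pm$ corresponds to $\tau=\pm c$. The slice of $\Pi$ at $\tau$ is a rectangle of area $p(\tau)$ and perimeter $64$.

Let $H\cong(\Z/2)^3$ be the subgroup of $\Aut(F)$ generated by the diagonal Klein four-group and the exchange of the two copies of $\C^2$. The exchange swaps $E_+$ and $E_-$, and the Klein four-group preserves them. No non-zero element of $\operatorname{Lie}G=\mathfrak{sl}_2\oplus\mathfrak{sl}_2\oplus\C$ is $H$-invariant.

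Take smooth curves of genera $g_1$ and $g_2$ meeting in two nodes, and an \'etale $H$-cover of this nodal curve which is connected over each component. Smooth the nodal curve with regular total space. After an \'etale base change the cover extends. We obtain, near $o$, a regular family of curves $\scC\to B$ with a free action of $H$, whose central fibre is $C_1\cup C_2$ with
$$C_1.C_2=16,\qquad K_{\scC/B}.C_i=16g_i=\kappa_i.$$

After a further \'etale base change, choose disjoint sections $x_j$ through smooth points of $C_1$, as follows. For $i=1,2$ take $k_i/4$ orbits of $H$, and give their sections the weight $\epsilon_j=c-w_i$. Each orbit splits into two orbits of the Klein four-group. Give the sections in one of these the sign $+$, and those in the other the sign $-$.

Let $\X_\rf$ be the blow-up of $\scC\times F$ along the subvarieties $x_j\times E_\pm$, with the assigned signs. Denote the exceptional divisors by $E_j$ and the projection by $\rho:\X_\rf\to\scC$. Let $\scD$ be the rational combination of $K_{\scC/B}$ and $C_2$ which has degree $y_0$ on $C_1$ and degree $\ell_0-y_0$ on $C_2$. Set
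$$\scL_\rf=L_F+\scD-\sum_j\epsilon_jE_j.$$
This is $\rho$-ample, since $0<\epsilon_j<2c$. It is also the sum of the nef class $L_F$, the effective divisor $\sum\epsilon_j(\rho^*x_j-E_j)$ which lies over the sections, and the relatively ample class $\scD-\sum\epsilon_jx_j$ from $\scC$. Hence it is ample over $B$ near $o$.

The family $(\X_\rf,\scL_\rf)$ is locally stable, and both $G$ and $H$ act on it. The action of $H$ is free. We denote a smooth fibre by $(X,L)$, and its base curve by $C$.

Under $T$, the sections of $m\scL_\rf$ of weight $mw$, where $w=(\tau,\sigma_1,\sigma_2)\in\Pi$, are the sections on $\scC$ of $m\scD_\tau$, where
$$\scD_\tau=\scD-\sum_j\max(\pm\tau-c+\epsilon_j,0)\,x_j.$$
This divisor has degree $y(\tau)$ on $C_1$, and degree $\ell(\tau)$ on $C$.

Let $\Sigma$ be the strict transform of the product of $\scC$ with the toric boundary of $F$. Each centre of the blow-up lies in exactly one boundary component. Therefore
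\begin{equation}\label{eq:crepant}
K_{\X_\rf/B}+\Sigma=\rho^*K_{\scC/B},
\end{equation}
and $(\X_\rf,\Sigma+\X_{\rf,o})$ is log canonical. It follows that the average scalar curvature of $(X,L)$ is
$$\frac{\int_{\partial\Pi}\ell-\kappa\operatorname{vol}\Pi}{\int_\Pi\ell},$$
where $\partial\Pi$ carries the lattice measure. By \eqref{eq:ell} this equals $64/265$, as promised.

\subsection{Equivariant models}
Let $(\X,\scL)$ be a $T$-equivariant model over $B_e$. We use the description of normal varieties with a torus action due to Altmann-Hausen \cite{AH}, applied to the cone over $(\X,\scL)$. It provides a regular model $\scC'$ dominating $\scC\times_BB_e$, and relatively semiample $\Q$-divisors
$$\scD_w=\scD_\tau+V_w\qquad(w\in\Pi),$$
such that the sections of $m\scL$ of weight $mw$ are the sections of $\lfloor m\scD_w\rfloor$. The divisors $V_w$ are supported over $o$, and their coefficients are concave piecewise affine functions of $w$.

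Write $V_w=-\sum_ih_i(w)C_i+V_w^\perp$, where the $C_i$ are pulled back from $\scC$, and $V_w^\perp$ is exceptional over $\scC\times_BB_e$. The functions $h_i$ are convex. Define
\begin{equation}\label{eq:U}
U(w)=-\frac{\scD_w^2-\scD_\tau^2}{2e}=\sum_ih_i\,\scD_\tau.C_i-\frac12\Big(\sum_ih_iC_i\Big)^2+q(w),
\end{equation}
where the intersection numbers on the right are taken on $\scC$, and $q=-(V_w^\perp)^2/2e\geq0$. We use a bar for the average of a function over the slice of $\Pi$ at $\tau$. The $\bar h_i$ are convex in $\tau$, because the slices vary affinely.

\begin{proposition}\label{prop:formula}
We have
$$\frac{\CM(\X,\scL)-\CM(\X_\rf,\scL_\rf)}{24}\geq\int\bar U\,d\nu-\sum_i\kappa_i\int\bar h_i\,p\,d\tau.$$
Equality holds if $U$ depends only on $\tau$ and every component of $\X_o$ is a log canonical place of $(\X_\rf,\Sigma+\X_{\rf,o})$, or of its base change.
\end{proposition}

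\begin{proof}
Write $[\,\cdot\,]$ for $1/e$ times the difference between an intersection number on $\X$ and the corresponding one on the base change of $\X_\rf$. Sum the asymptotic Riemann-Roch formula for the nef divisors $\scD_w$ over all weights. This gives
$$[\scL^5]=-5!\int_\Pi U.$$
The same argument applies to $\scL+\epsilon\rho^*K_{\scC/B}$, on a model where $\rho$ is a morphism, with $\scD_w$ replaced by $\scD_w+\epsilon K_{\scC/B}$. It also applies to the restriction of $\scL$ to the closure of each component of $\Sigma$, whose weights lie on a facet of $\Pi$. We obtain
$$[\rho^*K_{\scC/B}.\scL^4]=-4!\int_\Pi\sum_i\kappa_ih_i,\qquad[\Sigma.\scL^4]=-4!\int_{\partial\Pi}U.$$

By \eqref{eq:crepant}, $K^{\log}_\X=\rho^*K_{\scC/B}-\Sigma+\sum_EA(E)E$ on $\X$. Here $E$ runs over the components of $\X_o$, and $A(E)\geq0$ is the log discrepancy with respect to the pair in the statement. Setting $\Ent=(24e)^{-1}\sum A(E)\,\scL^4.E\geq0$, the left hand side of the proposition is therefore
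$$\Ent+\int_{\partial\Pi}U-\bar S\int_\Pi U-\int_\Pi\sum_i\kappa_ih_i.$$

For fixed $\tau$, the function $U$ is convex in $(\sigma_1,\sigma_2)$. Indeed, $\scD_w$ is concave in $w$, and the self-intersection is increasing and concave on the relatively nef extensions of a fixed divisor. So the integral of $U$ over the boundary of the rectangle at $\tau$ is at least $64\,\bar U(\tau)$. The facets $\tau=\pm c$ contribute $p(c)\bar U(\pm c)$. Since $64-\bar Sp=W$, the result follows.
\end{proof}

The proof applies equally to the constant family $X\times\pr^1$. There $\scC=C\times\pr^1$ has one central component, with $\kappa$ in place of the $\kappa_i$, and the reference model has CM degree zero.

\begin{proposition}\label{prop:csck}
Every smooth fibre $(X,L)$ admits an $H$-invariant cscK metric.
\end{proposition}

\begin{proof}
The group $\Aut_0(X,L)$ acts trivially on $C$ and descends to $C\times F$. As $C$ is projective and $G$ is affine, it equals $G$. The Futaki invariant is an $H$-invariant linear form on $\operatorname{Lie}G$, so it vanishes.

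Consider a normal $G$-equivariant test configuration. The sections of $mL_F$ with fixed $\tau$ form an irreducible representation of $\mathrm{SL}_2\times\mathrm{SL}_2$, so $\scD_w$ depends only on $\tau$. By \eqref{eq:U}, $U=\ell h+q$ with $h$ convex and $q\geq0$. Proposition \ref{prop:formula}, equation \eqref{eq:parts} and Lemma \ref{lem:g2} give
$$\frac{\CM}{24}\geq\int\Phi\,h''+\int q\,d\nu\geq\int(c^2-\tau^2)h''+\int qW\,d\tau.$$

The largest normalised weight is $-\min h$, and the mean weight is $-24\int Up\,d\tau/L^4$. Thus
$$J=\frac{24}{L^4}\int\big(\ell\,(h-\min h)+q\big)\,p\,d\tau.$$
Twisting by the centre adds a linear function to $h$ and does not change $q$. Choose the twist for which $h$ attains its minimum at $0$. Then $\int(h-\min h)\,d\tau\leq\frac12\int(c-|\tau|)^2h''$. Hence $\CM\geq\delta J$ for this twist, with $\delta>0$ independent of the test configuration. Theorem \ref{thm:Tru} provides a cscK metric.

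The cscK metrics in $c_1(L)$ form a single $G$-orbit \cite{BB}. With the Mabuchi metric, this orbit is a simply connected symmetric space of non-positive curvature, on which the finite group $H$ acts by isometries. So $H$ has a fixed point.
\end{proof}

\subsection{The infimum}
We return to the degenerating family.

\begin{proposition}\label{prop:inf}
We have
$$\CM_{\inf}=\CM(\X_\rf,\scL_\rf)-\frac34\int(z-y)^2\,d\nu,$$
and the infimum is approached by $H$-equivariant models.
\end{proposition}

\begin{proof}
For functions $h_1,h_2$ on $[-c,c]$, set
$$Q(h_1,h_2)=\int\big(yh_1+(\ell-y)h_2+8(h_1-h_2)^2\big)\,d\nu-\int(\kappa_1h_1+\kappa_2h_2)\,p\,d\tau.$$
Since $C_1^2=C_2^2=-16$, the first integrand is $U-q$, by \eqref{eq:U}. By Proposition \ref{prop:formula} and Jensen's inequality, every $T$-equivariant model satisfies
$$\CM(\X,\scL)-\CM(\X_\rf,\scL_\rf)\geq24\,Q(\bar h_1,\bar h_2).$$

Substitute $y=z-16h^*$ and use \eqref{eq:parts}. For Lipschitz convex $h_1,h_2$ we get
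$$Q(h_1,h_2)=\int\Phi_1h_1''+\int\Phi_2h_2''+8\int(h_1-h_2-h^*)^2\,d\nu-8\int(h^*)^2\,d\nu.$$
The first three terms are non-negative. They all vanish for $(h_1,h_2)=(h^*,0)$, because $(h^*)''$ is supported in $I$, where $\Phi_1=0$. So the minimum of $24Q$ over convex functions is
$$-192\int(h^*)^2\,d\nu=-\frac34\int(z-y)^2\,d\nu.$$
By Corollary \ref{cor:equiv}, this proves the lower bound for all models.

For the upper bound, approximate $h^*$ uniformly by an even, convex, rational piecewise affine function $h$. The divisor $\scD_\tau-h(\tau)C_1$ has degree $y+16h$ on $C_1$ and degree $\ell-y-16h$ on $C_2$. These are close to $z$ and $\ell-z$, so it is relatively ample for every $\tau$.

Consider the algebra whose piece of degree $m$ and weight $mw$ consists of the sections of $\lfloor m(\scD_\tau-h(\tau)C_1)\rfloor$. The divisor is affine in $\tau$ on finitely many rational intervals, and it is relatively ample. Hence the algebra is finitely generated. It defines a model which is equivariant for $T$ and $H$, with $\scD_w=\scD_\tau-h(\tau)C_1$.

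This algebra is cut out from that of the generic fibre by finitely many valuations: one over $C_1$ for each affine piece of $h$, and one over $C_2$. Each is monomial in $C_i\times F$ and the toric boundary, and so is a log canonical place. The model is therefore normal, and the components of its central fibre are among these valuations. Thus equality holds in Proposition \ref{prop:formula}, and the CM degree is $\CM(\X_\rf,\scL_\rf)+24Q(h,0)$. Letting $h\to h^*$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We take the family with fibres $Y=X/H$, with the induced polarisation. These are smooth fourfolds, since $H$ acts freely. They admit cscK metrics by Proposition \ref{prop:csck}. Their polarised automorphism groups are finite, as $\operatorname{Lie}G$ has no $H$-invariants.

Models of this family correspond to $H$-equivariant models of the family of the $X$, through normalisation and taking quotients. The class $K^{\log}$ is preserved by pullback under a finite map which is \'etale on the general fibre. So differences of CM degrees are multiplied by $|H|=8$. By Proposition \ref{prop:inf}, for the family of the $Y$ we have
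$$\CM_{\inf}\in\Q-\frac3{32}\int(z-y)^2\,d\nu.$$

Outside $I$, the integrand is piecewise polynomial with rational coefficients and break points. On $I$ we have $z=\kappa_1p/W$, so
$$(z-y)^2W=\frac{265^2\kappa_1^2}{\bar S}\cdot\frac1{\tau^2+9}+(\text{a polynomial with rational coefficients})$$
on each of the two intervals. Finally
$$\int_2^{15}\frac{d\tau}{\tau^2+9}=\frac13\left(\arctan5-\arctan\frac23\right)=\frac\pi{12}.$$
Hence $\CM_{\inf}=r+r'\pi$, with $r,r'$ rational and $r'<0$.

Suppose that a real model $(\X,\scL)$ attains the infimum. Write $\scL=\scL_0+\sum a_jD_j$, where $\scL_0$ is a $\Q$-line bundle and the $D_j$ are Cartier divisors over $o$. The CM degree is a polynomial in the $a_j$ with rational coefficients. Relative ampleness is an open condition on the $a_j$, so the given point is a local minimum, and $\CM_{\inf}$ is a critical value of this polynomial. But the critical values of a polynomial with rational coefficients form a finite set which is invariant under $\Aut(\C/\Q)$, so they are algebraic. This contradicts the transcendence of $\pi$.

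Thus no real model attains the infimum. By Corollary \ref{cor:min}, no limit is K-semistable, whether its polarisation is rational or real.
\end{proof}

\end{document}
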